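\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{parg}[thm]{}
\newcommand{\w}{\widetilde}
\newcommand{\ma}{\mathcal}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}_1}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\sm}{\mathrm{sm}}

\title{The classification of Fano $4$-folds with $b_2\geq 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent A smooth complex Fano $4$-fold with Picard number at least $10$ is a product of del Pezzo surfaces \cite{C25}. Just below this bound other examples appear. One is the variety $\ma{G}$ of lines on the intersection of two quadrics in $\pr^6$, which has Picard number $8$. In \cite{C15} Casagrande identified $\ma{G}$ with a moduli space of quasiparabolic vector bundles on $\pr^1$, and hence with the Fano model of the blow-up of $\pr^4$ at $7$ points. Here the \emph{Fano model} of a smooth projective variety is a smooth Fano variety isomorphic to it in codimension one; it is unique when it exists.

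In this paper we determine the Fano $4$-folds with Picard number $7$, $8$ and $9$.

\begin{thm*}
Let $X$ be a smooth Fano $4$-fold with $\rho_X\geq 7$, having a small elementary contraction. Then $X$ is the Fano model of one of the following:
\begin{enumerate}[$(i)$]
\item the blow-up of $\pr^4$ at $r$ points, $r\in\{6,7,8\}$;
\item the blow-up of a cubic $4$-fold at its $r$ double points, $r\in\{6,7,8\}$;
\item the blow-up of $\pr^2\times\pr^2$ along $a$ pairwise transverse surfaces of the form $\text{line}\times\text{line}$, and then along the transforms of $b$ disjoint curves of bidegree $(1,1)$, each meeting all these surfaces, where $a\leq 5$, $b\leq 2$, and $a+b\geq 5$.
\end{enumerate}
Each of these twelve cases occurs, and gives exactly one deformation family.
\end{thm*}

\noindent The invariants of the twelve families are as follows.
{\footnotesize
$$\begin{array}{c|ccc|ccc|cccccc}
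&\multicolumn{3}{c|}{(i)}&\multicolumn{3}{c|}{(ii)}&\multicolumn{6}{c}{(iii)}\\
r\text{ or }a,b&6&7&8&6&7&8&3,2&4,1&5,0&4,2&5,1&5,2\\ \hline
\rho&7&8&9&7&8&9&7&7&7&8&8&9\\
(-K)^4&154&80&13&66&40&16&97&122&121&64&78&37\\
h^0(-K)&36&21&6&19&13&7&25&30&30&18&21&12
\end{array}$$}

If $\rho_X\geq 7$ and $X$ has no small elementary contraction, then $X$ is either a product of surfaces, or the blow-up of a cubic $4$-fold along $6$, $7$ or $8$ planes meeting pairwise in a point \cite[Th.~1.2]{C25}. Secci \cite{Se} has shown that these blow-ups occur. The Theorem therefore completes the list of Fano $4$-folds with $b_2\geq 7$.

Five of the twelve families are in the literature: the three in $(i)$ (see \cite{C15,CCF}), and the two of degrees $66$ and $121$ found by Casagrande and Secci \cite{CS}. Some of the others appear as candidates in \cite{CS,C25}. In the presence of a small contraction, the only classification available was that of \cite{CS}, for $4$-folds with a rational conic bundle of relative Picard number two. Case $(ii)$ with $r=7,8$ shows that one clause of that result has to be dropped, see \S\ref{clause}.

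The proof rests on Casagrande's theory of fixed prime divisors, recalled in \S\ref{known}. We take a fixed divisor $D$ whose contraction requires flips, and examine all the facets of the effective cone that contain $D$. Each facet is dual to a covering family of rational curves of degree at most $5$, and we specialize these curves to $D$. Unless $X$ is as in $(i)$ or $(ii)$, some facet yields a fibration in planes with many reducible fibers, and this leads to $(iii)$. The divisors swept out by curves of degree one in \S\ref{local} were introduced in \cite{C22}. Parts of Lemmas \ref{ruled} and \ref{adj} can be found in \cite{C17,C20,C22}. The use of a branch divisor in \ref{web} follows an idea of Hwang and Mok, see \cite{Hw}.

Quasiparabolic bundles give the examples. The largest family in $(iii)$ is a blow-up of $\ma{G}$, and the largest in $(ii)$ consists of theta divisors in the moduli space with eight marked points.

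\section{Preliminaries}
\subsection{Notations}
We work over $\mathbb{C}$. Up to the end of \ref{endQ}, $X$ is a smooth Fano $4$-fold with $\rho:=\rho_X\geq 7$, not a product of surfaces. We use the same letter for a curve or divisor and for its numerical class. For $W\subset X$ closed, $\N(W)\subset\N(X)$ is the span of the curves in $W$.

\emph{Degree} means anticanonical degree, and a \emph{$d$-curve} is a rational curve of degree $d$. A class is \emph{free} if it is the class of a free rational curve. For rational curves we refer to \cite{Ko}.

A SQM is a small $\mathbb{Q}$-factorial modification, and a rational contraction is a SQM followed by a contraction. A prime divisor is \emph{fixed} if it is its own stable base locus. A face of $\Eff(X)$ is \emph{movable} if it contains a non-zero movable class, and \emph{fixed} otherwise. A fixed face $\sigma$ is simplicial, and is generated by fixed prime divisors, its \emph{members}; we write $|\sigma|$ for their number. Two fixed prime divisors are \emph{adjacent} if they span a fixed face.

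A Mori dream space without fixed divisors has Picard number at most its dimension. Indeed it has an elementary rational contraction of fiber type, whose target has no fixed divisors either.

\subsection{Flips and fixed divisors}\label{known}
We use the following results.
\begin{enumerate}[(F1)]
\item \cite[Rem.~3.6, 3.7]{C13} Every SQM of a smooth Fano $4$-fold is smooth. It is obtained by flipping disjoint \emph{exceptional planes} $L\cong\pr^2$, with normal bundle $\ol(-1)^{\oplus 2}$, into \emph{exceptional lines} $\ell$, with normal bundle $\ol(-1)^{\oplus 3}$ and degree $-1$. Any other curve, meeting the exceptional lines $s$ times, has degree $\geq 1+s$. Every rational contraction is a $K$-negative morphism on some SQM.
\item \cite[Th.~5.1, Lemma 5.25]{C17} Let $D\subset X$ be a fixed prime divisor. After $D$-negative flips $X\dasharrow\w{X}$, the transform $\w{D}$ is contracted by an elementary contraction $\w{X}\to Y$ with $Y$ Fano. This is the blow-up of a smooth point (type $(3,0)^{\sm}$), of a smooth curve $\Gamma$ in a smooth $Y$ (type $(3,1)^{\sm}$), of a double point (type $(3,0)^Q$), or of a surface (type $(3,2)$). In type $(3,0)^Q$, $\w{D}$ is a quadric of rank $\geq 4$. In type $(3,2)$, $\w{X}=X$. A general line in a fiber gives a curve $C_D\subset X$ with $D\cdot C_D=-1$, of degree $c_D=3,2,2,1$ respectively. Every elementary contraction of $D$, on any SQM, contracts $C_D$.
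\item \cite[Th.~1.1, 1.9]{C25} We have $\rho\leq 9$, and $\dim\N(D)\geq\rho-1$ for every prime divisor $D$.
\item \cite[Cor.~1.8]{C25} A movable face of $\Eff(X)$ has dimension $\geq\rho-4\geq 3$.
\end{enumerate}
By (F2), an effective class is movable if and only if it is non-negative on every $C_D$. By (F3), all the divisors disjoint from a given prime divisor are proportional.

An exceptional plane will always be one that is flipped by some SQM $X'$, and $L$ also denotes the class of a line in it. Then $\ell=-L$ in $\N(X')=\N(X)$, and
\begin{equation}\label{flip}
(A_1A_2A_3A_4)_X=(A_1A_2A_3A_4)_{X'}+\sum_L\prod_i(A_i\cdot L).
\end{equation}
Finally, by \cite{C20}:
\begin{enumerate}[(F5)]
\item A rational contraction of $X$ onto a surface factors through an equidimensional $K$-negative contraction $f\colon X'\to S$, where $X'$ is a SQM and $S$ is a smooth rational surface.
\end{enumerate}
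A component $B$ of a reducible divisor $f^{-1}(\text{irreducible curve})$ can be contracted over $S$, so it is fixed and $f_*C_B=0$. In particular it is of type $(3,1)^{\sm}$ or $(3,2)$.

\subsection{Ruled divisors}
A $1$-curve moves in a family of dimension $\geq 2$, which sweeps out a surface or a divisor. If a prime divisor $G$ is covered by $1$-curves of class $V$, we say that $G$ is \emph{ruled}, and that $V$ is a \emph{ruling class}.

The members of such a family that meet a closed set $W$ sweep out a set whose curves lie in $\N(W)+\mathbb{R}V$. So by (F3), if they all meet $W$, then $\dim\N(W)\geq 5$.

\begin{lemma}\label{ruled}
Let $G$ be ruled by $V$.
\begin{enumerate}[$(a)$]
\item $G$ contains no exceptional plane.
\item Finitely many $1$-curves of $G$ pass through its general point, all of class $V$.
\item If $G'\neq G$ is ruled by $V'$ and $G'\cdot V=0$, then $G\cdot V'=0$.
\end{enumerate}
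\end{lemma}
\begin{proof}
$(a)$ If $L\subset G$, the members meeting $L$ do not cover $G$. So those through a general point of $L$ lie in $L$, and $V=L$. But $V$ is effective on every SQM.

$(b)$ Otherwise the general point of $G$ lies on a surface swept out by chains of curves from two given families. These surfaces all meet a fixed complete intersection curve in $G$, so $\dim\N(G)\leq 3$.

$(c)$ Each component $W$ of $G\cap G'$ is a ruled surface, so $\dim\N(W)\leq 2$. Hence $W$ cannot meet all the curves $V'$.
\end{proof}

\subsection{Curves in a fixed divisor}\label{local}
We say that a fixed prime divisor $D$ is \emph{of flip type} if it is not of type $(3,2)$. The planes flipped in (F2) form the stable base locus of $-K_X+c_DD$. They are the exceptional planes with $\mu_L:=-D\cdot L>0$, and we call them the \emph{planes of $D$}. They exist by (F3), so $D$ is not ruled. No exceptional line lies in $\w{D}$: it would dominate $\Gamma$, and the lines in the fibers that meet it would rule $D$.

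We identify $\N(Y)$ with $D^{\perp}\subset\N(X)$. The image of $\ell$ in $Y$ has class $\mu_LC_D-L$ and degree $c_D\mu_L-1$. If $C\subset D$ is a curve not contained in a plane of $D$, then
\begin{equation}\label{class}
C+(D\cdot C)C_D=k\Gamma+\sum_L n_L(\mu_LC_D-L).
\end{equation}
Here $k\geq 0$ is the degree over $\Gamma$ of the transform of $C$ (the term is absent if $\w{D}$ maps to a point), and $n_L\geq 0$ is the multiplicity with which this transform meets $\ell$.

\medskip

For the rest of \S\ref{local} let $c_D=2$. By (F1), a line in a fiber of $\w{D}\to Y$ meets the exceptional lines at most once. The lines through a point of $\ell\cap\w{D}$ give $1$-curves of class $C_D-L$, which sweep out a surface $F_L\subset D$. Since $\dim\N(F_L)=2$, their deformations do not stay in $F_L$. Thus $C_D-L$ is a ruling class.

If $\mu_L=1$ we call $C_D-L$ a \emph{simple class} of $D$. Let $C_1,\dotsc,C_t$ be the distinct simple classes, and $m_a$ the number of planes giving $C_a$. We call $D$ \emph{linear} if it is of type $(3,1)^{\sm}$ and $\Gamma$ is a $1$-curve. In that case all sections of $\w{D}\to\Gamma$ have positive degree, so $\Gamma$ has normal bundle $\ol^{\oplus 2}\oplus\ol(-1)$, and $\w{D}$ is the blow-up of $\pr^3$ along a line.

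By \eqref{class}, the $1$-curves $C\subset D$ with $D\cdot C=0$ are the rulings of the $F_L$ with $\mu_L=1$ and, if $D$ is linear, the minimal sections of $\w{D}\to\Gamma$, which have class $\Gamma$. This gives:
\begin{equation}\label{meet}
\begin{minipage}{0.85\textwidth}
if $G$ is ruled by $V$ and $D\cdot V=0$, then either $G\cap D=\emptyset$, or $V$ is a simple class, or $D$ is linear and $V=\Gamma$.
\end{minipage}
\end{equation}
A general such curve has normal bundle $\ol\oplus\ol(-1)$ in $D$, and $\ol^{\oplus 2}\oplus\ol(-1)$ in $X$. So its deformations sweep out a branch transverse to $D$.

Let $E_a$ be the sum of the divisors ruled by $C_a$. Unless $D$ is linear and $C_a=\Gamma$, the divisor $E_a$ cuts on $D$ the sum of the $m_a$ corresponding surfaces $F_L$. It meets each of these $m_a$ planes along a conic (type $(3,0)^Q$) or a line (type $(3,1)^{\sm}$), and is disjoint from the other planes of $D$. Hence
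\begin{align}
&(3,0)^Q: && E_a\cdot C_D=m_a, && E_a\cdot C_b=m_a-2\delta_{ab};\label{Q}\\
&(3,1)^{\sm}: && E_a\cdot C_D=0, && E_a\cdot C_b=-\delta_{ab},\qquad E_a\cdot\Gamma=m_a.\label{C}
\end{align}
In \eqref{C}, $E_a$ is a fixed prime divisor of type $(3,2)$, which we call a \emph{satellite} of $D$. The divisor $D$ and its satellites span a fixed face.

If $D$ is linear, we find in the same way that the sum $E_\Gamma$ of the divisors ruled by $\Gamma$ has degree $1$ on $C_D$ and on every $C_a\neq\Gamma$. Its degree on $\Gamma$ is $-1$, unless $\Gamma$ is a simple class.

We call a \emph{carrier} of $D$ a divisor $E_\Gamma$ with $E_\Gamma\cdot\Gamma=-1$, or a divisor $E_a$ in \eqref{Q} with $m_a=1$. It is of type $(3,2)$, and has degree $1$ on $C_D$. A carrier is not adjacent to another carrier or to a satellite of $D$, since their sum is movable.

A class is \emph{$D$-decomposable} if it is a sum of simple classes (type $(3,0)^Q$), or $k\Gamma$ plus a sum of simple classes with $k\geq 1$ (type $(3,1)^{\sm}$). By \eqref{C}, a $D$-decomposable class of degree $d$ is orthogonal to at most $d-1$ satellites.

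\begin{lemma}\label{low}
Let $c_D=2$.
\begin{enumerate}[$(a)$]
\item A free class of degree $2$ in $D^\perp$ is $D$-decomposable.
\item In type $(3,0)^Q$, $C_a+C_b$ is free if $a\neq b$ or $m_a\geq 2$. If $D$ is linear, $\Gamma+C_a$ is free. In particular, if a simple class (or $\Gamma$, for $D$ linear) is non-negative on $\Eff(X)$, then its double is free.
\item Let $h\in D^\perp$ have degree $3$. Suppose that $h$ is free, or that $h-C_D$ is the class of a $1$-curve. Then either $h$ is $D$-decomposable, or $h-C_D$ is a ruling class and $h$ is free.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ As $D$ is not ruled, a limit of these curves through a general point of $D$ is irreducible. It then lies in $D$, and \eqref{class} applies.

$(b)$ Take the conics in the quadric through two of the points $\ell\cap\w{D}$, or the lines in $\pr^3$ through one of them. They are free in $D$, and have degree zero on $D$.

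$(c)$ Let $h$ be free. Take a limit cycle in $\w{X}$ through a general point of $\w{D}$, and let $\Theta$ be its image in $Y$. A component of $\Theta$ that meets the center of the blow-up, and is not $\Gamma$, either has degree $3$ or is the image of some $\ell$ with $\mu_L=1$.

A component of degree $3$ has as transform a $1$-curve, or an exceptional line with $\mu_L=2$. In both cases $h-C_D$ is the class of a $1$-curve. If there is no such component and $h$ is not decomposable, then some component avoids the center. By (F1), $\Theta$ is then the image of one $\ell$ plus a $2$-curve. The only component in $\w{D}$ is a line meeting $\ell$, and this does not contain a general point.

So assume that $V=h-C_D$ is the class of a $1$-curve. If its deformations sweep out a surface, any two points of this surface lie on one of them. As $D\cdot V=1$, one of them lies in $D$. By \eqref{class}, $h$ is decomposable or $V=C_D-L$.

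Finally let $V$ rule $G$. The connected curves $V\cup C_D$ form a $3$-dimensional family covering $G\cup D$, and they deform in dimension $\geq 4$. Their smoothings sweep out an irreducible set containing $G\cup D$, so $h$ is free.
\end{proof}

\subsection{Fixed faces}
\begin{lemma}\label{adj}
Let $B$ and $D$ be adjacent.
\begin{enumerate}[$(a)$]
\item If both are of type $(3,2)$, then $B\cdot C_D=D\cdot C_B=0$.
\item If only $B$ is of type $(3,2)$, then $D\cdot C_B=0$, and $B$ is disjoint from $D$, or a satellite of $D$, or a carrier of $D$.
\item If both are of flip type, then $B\cap D$ is a union of common planes of $B$ and $D$. Moreover $B$ has degree zero on $C_D$ and on $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $B+D$ is not movable, one of $B\cdot C_D$ and $D\cdot C_B$ is zero. So $(a)$ follows from Lemma \ref{ruled}.

Let $D$ be of flip type, with $B\cdot C_D=0$. Then $B\cap D$ is a union of planes of $D$ and, in type $(3,1)^{\sm}$, of transforms $\Pi\cong\pr^2$ or $\mathbb{F}_1$ of fibers over $\Gamma$. If $B$ is of type $(3,2)$, none of these meets all the curves $C_B$, so $D\cdot C_B=0$. Now \eqref{class} and \eqref{meet} give $(b)$.

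For $(c)$, suppose that $\Pi\subset B$, and let $\w{B}$ be as in (F2) for $B$. Since $\w{B}$ contains no exceptional line, no plane of $B$ meets $\Pi$ in an isolated point. The only curve of $\Pi$ that can lie in such a plane is the negative section of $\mathbb{F}_1$, as the others have classes that are effective on every SQM. So the transform of $\Pi$ in $\w{B}$ is $\pr^2$, or $\mathbb{F}_1$ ruled by $1$-curves. It has no map onto a curve contracting only curves of even degree. Hence it lies in a fiber of the contraction of $\w{B}$, and $C_D$ is proportional to $C_B$, which is absurd. Thus the transform of $B$ is disjoint from $\w{D}$, and $(c)$ follows.
\end{proof}

Let $\sigma$ be a fixed face. There is a birational rational contraction $X\dasharrow Z$ whose exceptional divisors are the members of $\sigma$. We call their images in $Z$ the \emph{centers}. The kernel of $\N(X)\to\N(Z)$ is spanned by the $C_B$, $B\in\sigma$, and we identify $\N(Z)$ with $\sigma^\perp$.

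Let $B^+$ be the sum of $B$ and of the members having $B$ as a carrier. By Lemma \ref{adj}, the divisors $-B^+$ form the basis dual to the $C_B$. So any divisor on $X$ can be made trivial on all the $C_B$ by adding an integral combination of members, and it then descends to $Z$. Thus $Z$ is locally factorial. The discrepancy of $B$ is $c_B+1$ if $B$ has a carrier in $\sigma$, and $c_B$ otherwise.

Let $Z_B\to Z$ be the extraction of $B$ alone. On a SQM of $X$ that dominates $Z_B$, the preimage of the center of $B$ is the support of $B^+$.

\begin{lemma}\label{face}
\begin{enumerate}[$(a)$]
\item The center of a member of type $(3,2)$ is a surface. The center of a member of type $(3,1)^{\sm}$ without carrier in $\sigma$ is a curve, contained in no other center. All other centers are points. Members of flip type have disjoint centers.
\item If $Z$ is smooth, each member is generically the ordinary blow-up of its center. Meeting a surface, curve, or point center lowers the degree of the transform of a curve by at least $1$, $2$, or $3$ respectively.
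\item If all members are of flip type, we can take $Z$ Fano. Its blow-up along the centers is the SQM of $X$ that flips the planes of the members.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ If the center of $B$ were smaller than stated, there would be a general curve $C\subset B$ contracted in $Z$ but not in the variety $Y$ given by (F2) for $B$. Then $C+\sum_{B'\neq B}(B'^+\cdot C)C_{B'}$ would be a multiple of $C_B$. But it is effective and non-zero in $Y$.

The other assertions follow from the description of the preimage of a center. For instance, if the centers of $D$ and $D'$ met, then $D'$ would contain $D$ or a surface $\Pi\subset D$, against Lemma \ref{adj}.

$(b)$ The discrepancy of a member is at most the codimension of its center minus one.

$(c)$ By Lemma \ref{adj}, the stable base locus of $-K_X+\sum c_DD$ is the disjoint union of the planes of the members. After flipping them, this divisor is nef, and vanishes only on the curves contracted in (F2).
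\end{proof}

We will use $(b)$ together with the fact that a SQM of $X$ has only finitely many curves of degree $\leq 0$.

\subsection{Facets}\label{facets}
Let $\tau$ be a facet of $\Eff(X)$, and $\sigma$ a fixed face, maximal among those contained in $\tau$. Up to a SQM, $Z$ has an elementary contraction of fiber type $Z\to T$ whose fibers are orthogonal to $\tau$. The base $T$ has no fixed divisors, so
$$|\sigma|=\rho-1-\rho_T\geq\rho-1-\dim T.$$
The facet is fixed exactly when $T$ is a point. A member of $\sigma$ is \emph{horizontal} if its center dominates $T$, and \emph{vertical} otherwise. Let $e$ be the minimal degree of a rational curve in a fiber through a very general point of $Z$.

\begin{lemma}\label{facet}
\begin{enumerate}[$(a)$]
\item The line $\tau^\perp$ contains a free class $h$ of degree $e$. This class is not a positive combination of free classes of smaller degree.
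\item We have $2\leq e\leq 5-\dim T$. If $e=5$, then $Z\cong\pr^4$. If $e=4$ and $T=\pr^1$, then $Z$ is a $\pr^3$-bundle.
\item Suppose that $e=4-\dim T$, and that the center of $B\in\sigma$ meets the general fiber in positive dimension. Then $h-C_B$ is free.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ The transform of a minimal curve is free, of class $h-\sum n_BC_B$ with $h\in\tau^\perp$ and $n_B\geq 0$. If a general free curve meets $B$, we can attach a curve $C_B$ and smooth the union to a free curve. We do this first for the members of flip type and then for the others, and reach $h$. The last assertion holds because $h$ is extremal in the dual cone of $\Eff(X)$.

$(b)$ The minimal curves through a general point do not break, so they sweep out a variety of dimension $e-1$. Suppose that this is the whole fiber. By \cite[Th.~0.2]{CMS}, a normal projective variety covered by such an unsplit family through a general point is the quotient of a projective space by the fundamental group of its smooth locus. The fibers of a SQM of $X$ are simply connected, so here this group is normally generated by loops around the members of $\sigma$. The curves $C_B$ kill these loops, so the fiber is $\pr^{e-1}$.

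If $T=\pr^1$, Tsen's theorem gives a divisor on $Z$ of degree $1$ on $h$. It is Cartier and relatively ample. An equidimensional contraction with such a divisor, and with general fiber a projective space, is a projective bundle \cite[Prop.~4.10]{AD}.

$(c)$ The minimal curves meeting a general multisection of $Z\to T$ sweep out a relatively ample divisor. So some minimal curve through a general point meets the center of $B$. Its transform, on a SQM dominating $Z_B$, has $n_B\geq 1$. We conclude as in $(a)$.
\end{proof}

\section{Proof of the Theorem}
\begin{parg}
Let $X$ have a small elementary contraction. Then $X$ is not a product of surfaces, and contains an exceptional plane $L$. Some effective divisor is negative on $L$, hence by (F4) so is some fixed prime divisor. By Lemma \ref{ruled} it is of flip type.

We treat type $(3,0)^{\sm}$ in \ref{points} and \ref{web}. In \ref{P}--\ref{cubic} we give criteria for $X$ to be as in $(ii)$ or $(iii)$, and in \ref{claim}--\ref{endQ} we show that one of them always applies. Existence and irreducibility are proved in \ref{exiii}--\ref{irr}.
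\end{parg}

\begin{parg}\label{points}
Suppose that $X$ has a divisor $D$ of type $(3,0)^{\sm}$, contracted to $p\in Y$. We show that all fixed prime divisors are of this type.

The smooth Fano $4$-fold $Y$ has no free $3$-curve. Indeed a limit through $p$ would consist of the image of an exceptional line and of a $1$-curve meeting it, against (F1). By \cite[Th.~1.1]{C12}, a Fano manifold with a prime divisor whose curves span a subspace of codimension $\geq 3$ is fibered in del Pezzo surfaces of Picard number $\geq 4$, and so has free $3$-curves. Hence the curves in any prime divisor of $Y$ span a subspace of dimension $\geq 4$.

Let $D'$ be adjacent to $D$, with $c_{D'}=2$. In $Y$, the curves of $D'$ are spanned by at most two classes together with the planes of $D'$ disjoint from $D$. So two of these planes, $L_1$ and $L_2$, have distinct classes. The classes $C_{D'}-L_i$ rule distinct divisors $G_i$, and have degree zero on $D$. By \eqref{class}, $G_1$ and $G_2$ are disjoint from $D$, hence proportional.

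The classes $\mu_LC_D-L$ are non-negative on $\Eff(Y)$, since the multiplicity of a divisor at $p$ is at least its multiplicity along $\ell$. By (F3) they span the hyperplane orthogonal to $G_1$. So $D$ and $G_1$ span a $2$-dimensional face, which is movable. This contradicts (F4).

Now let $E$ be adjacent to $D$ and of type $(3,2)$, so that $E\cap D=\emptyset$. Contracting both leaves Picard number $\geq 5$, so there is a third divisor adjacent to both. If it is of type $(3,2)$ it is disjoint from $D$, and if it is of type $(3,0)^{\sm}$ it is disjoint from $E$. Both contradict (F3). As the graph of edges of $\Eff(X)$ is connected, our assertion follows.
\end{parg}

\begin{parg}\label{web}
In the same situation, let $\sigma$ be a maximal fixed face. Then $X$ is the Fano model of the blow-up at $p_1,\dotsc,p_k$ of a smooth Fano $4$-fold $Z$ without fixed divisors. We have $\rho_Z\leq 4$, hence $k\geq 3$. We show that $Z$ is $\pr^4$ or $(\pr^1)^4$. Exceptional lines deform and can be flipped in families, so for this purpose we may assume that the points are general.

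As above $Z$ has no free $3$-curve. In a family of free $4$-curves, the members through a general point sweep out at most a surface. Otherwise those through $p_1$ would give a ruled divisor disjoint from the exceptional divisors over $p_2$ and $p_3$. So every facet containing $\sigma$ has $e=2$ or $e=5$. If $Z\not\cong\pr^4$, then every prime divisor of $Z$ has positive degree on some free $2$-curve.

Let $C\neq C'$ be free $2$-curves through a general point $x$. The smoothings of $C\cup C'$ through $x$ sweep out an irreducible surface $\Sigma$. This surface is swept out by the deformations of $C'$ meeting $C$, and also by those of $C$ meeting $C'$. These curves have trivial normal bundle, so they are the fibers of two rulings on a resolution of $\Sigma$. By generality, $x$ is a general point of $\Sigma$.

Each family of free $2$-curves has only one member through $x$. Otherwise, as $Z$ is simply connected, its evaluation map has a branch divisor. This is met transversally by a general free $2$-curve $C$ of some family. Then one irreducible family of curves meeting $C$ has two members through $x$. They are two fibers of the same ruling through a smooth point of $\Sigma$, which is impossible.

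So the families define rational line fields on $Z$, any two of which are integrable. Any set of them spans a foliation, whose leaves are the loci of chains and hence algebraic. Together they span the tangent space, since a first integral would give a divisor of degree zero on all free $2$-curves. Choose four independent ones, with members $C_1,\dotsc,C_4$. Omitting one at a time gives pencils $t_i\colon Z\dasharrow\pr^1$, with general member $T_i$, such that $T_i\cdot C_j=0$ for $j\neq i$ and $T_i\cdot C_i>0$. In particular $\rho_Z=4$.

The fibers of $t_i$ are irreducible, because $Z$ has no fixed divisors. They are reduced by \cite{GHS}, applied to a SQM where $t_i$ is regular. The surface generated by $C_i$ and $C_j$ is a general fiber of the rational contraction given by the other two pencils. It is a del Pezzo surface without free $3$-curves, so it is $\pr^1\times\pr^1$. It follows that the branch points of $t_{i|C_i}$ do not vary with $C_i$. A general $C_i$ is transverse to a given reduced fiber, so there are no branch points, and $T_i\cdot C_i=1$.

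Therefore $(t_1,\dotsc,t_4)$ is birational and $-K_Z=2\sum T_i$. The map contracts no divisor, and the Picard numbers agree, so $Z\cong(\pr^1)^4$.

We return to the original points. In $(\pr^1)^4$ no two of them have a common coordinate, since a curve through both would have degree $0$, $-2$ or $-4$ on the blow-up. The blow-up of $(\pr^1)^4$ at $(\infty,\dotsc,\infty)$ and the blow-up of $\pr^4$ at four points are compactifications of $\mathbb{C}^4$, isomorphic in codimension one. So in both cases $X$ is as in $(i)$.

\emph{From now on we assume that $X$ has no divisor of type $(3,0)^{\sm}$.}
\end{parg}

\begin{parg}\label{P}
Consider the following condition.
\begin{enumerate}[(P)]
\item Some facet with $e=3$ and $\dim T=2$ contains a divisor $D$ of flip type such that $h-C_D$ is a ruling class.
\end{enumerate}
In \ref{P}--\ref{P3} we show that (P) implies $(iii)$.

Let $f\colon X'\to S$ be given by (F5), and let $E$ be ruled by $V:=h-C_D$. Movable divisors are non-negative on $C_D$ and $V$, so $f$ contracts both. Hence $D$ is of type $(3,1)^{\sm}$, $D$ and $E$ lie over the same curve, and $f_*\Gamma\neq 0$. Thus no $D$-decomposable class is contracted. By Lemma \ref{low}$(a)$ the general fiber contains no free $2$-curve, so it is $\pr^2$.

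Let $D'$ be a component of type $(3,1)^{\sm}$ of the reducible preimage of a curve. For the same reason $h$ is not $D'$-decomposable. So $V':=h-C_{D'}$ rules a divisor $E'$ over the same curve. From $D'\cdot V'=1$ we get $E'\cdot V'<0$. Thus $E'$ is of type $(3,2)$, and $E'\cdot C_{D'}=1$. Then $D'+E'$ is trivial on $C_{D'}$ and $V'$, so it is the whole preimage.

Let $G$ be ruled by curves contracted by $f$, with $f(G)\neq f(D)$. We have $G\cdot V=0$, and all the curves $V$ meet $D$. So if $G$ were disjoint from $D$, it would also be disjoint from $E$, against (F3). By \eqref{meet}, $G$ is a satellite of $D$. By \eqref{C}, satellites alone cannot form the preimage of a curve.

Therefore the reducible preimages are divisors $D_i+E_i$ as above, over curves $\lambda_1,\dotsc,\lambda_k\subset S$, where $k=\rho-1-\rho_S$. Applying (F3) to $E$ gives $\rho_S\leq 2$.

Consider the smooth $3$-fold over a general curve in $S$. Away from the $\lambda_i$, the components of a fiber are permuted transitively by monodromy, and are not covered by $1$-curves. If there were several, by Mori's list of extremal rays they would be planes with normal bundle $\ol(-1)$, and two such planes cannot meet. So these fibers are irreducible, and after contracting the $D_i$ we get a $\pr^2$-bundle over the curve. The Brauer class of the generic fiber of $f$ is then unramified, hence trivial.

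As in Lemma \ref{facet}$(b)$, contracting $D_1,\dotsc,D_k$ over $S$ now gives $Z=\pr(\ma{F})$, with $\ma{F}$ locally free of rank $3$. The centers $\Gamma_i\subset Z$ are disjoint smooth curves. This holds on the Fano model of $Z$ by Lemma \ref{face}$(c)$. There only finitely many $1$-curves meet $\Gamma_i$, so no exceptional plane does.

By (F1), each $\Gamma_i\to\lambda_i$ is birational. Moreover every fiber meets $\bigcup\Gamma_i$ in length $\leq 2$, because a curvilinear scheme of length $3$ lies on a line or on a smooth conic.
\end{parg}

\begin{parg}\label{P2}
Let $\ma{Q}_i$ be the direct image on $S$ of $\ol_Z(1)_{|\Gamma_i}$. For $I\subset\{1,\dotsc,k\}$, the bound on the length gives an exact sequence
$$0\longrightarrow\ma{F}_I\longrightarrow\ma{F}\longrightarrow\bigoplus_{i\in I}\ma{Q}_i\longrightarrow 0.$$
The elementary transform $\pr(\ma{F}_I)$ is obtained from $X$ by contracting $E_i$ for $i\in I$, and $D_j$ for $j\notin I$.

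Suppose that $\rho_S=2$, and let $c$ be a general fiber of a ruling of $S$. By (F3) the curves $\lambda_i$ meet pairwise, so at least three of them meet $c$. By elementary transformations over $c$ we can make the degree of the bundle congruent to $2$ modulo $3$. Its minimal section then has degree $\leq 0$, a contradiction. Hence $S=\pr^2$ and $k\geq 5$.

Let $n_i$ be the degree of the plane curve $\lambda_i$. By \eqref{flip},
$$0<(-K_X)^3\cdot f^*\ol(1)\leq 81-8\sum n_i.$$
So $\sum n_i\leq 10$, and at most two of the $n_i$ exceed $2$.

Call $I$ \emph{admissible} if $3$ divides $c_1(\ma{F}_I)=c_1(\ma{F})-\sum_In_i$. In this case, over a line on which the splitting of $\ma{F}_I$ is not balanced, there is a section of degree $\leq 0$. So there are finitely many such lines. Since jumping lines form a divisor, there are none, and $\ma{F}_I$ is trivial up to twist \cite[I.3.2.1]{OSS}.

Thus $\pr(\ma{F}_I)=\pr^2\times\pr^2$. The center of $D_j$, $j\notin I$, is a family of points of the second factor, parametrized by $\Gamma_j$. The center of $E_i$, $i\in I$, is a family of lines. We call an index \emph{$I$-constant} if its family is constant.

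Let $J\subsetneq J'$ be admissible, and twist so that $\ma{F}_J=\ol^{\oplus 3}$. We have
\begin{equation}\label{res}
0\longrightarrow\ol(-s)^{\oplus 3}\longrightarrow\ol^{\oplus 3}\longrightarrow\bigoplus_{j\in J'\smallsetminus J}\ma{Q}_j\longrightarrow 0
\end{equation}
with $s\geq 1$. Hence $H^0(\ma{Q}_j(-1))=0$ and $\sum h^0(\ma{Q}_j)=3$. We deduce:
\begin{enumerate}[(A)]
\item if $|J'\smallsetminus J|=3$, then these three indices are $J$-constant;
\item no $i\in J$ is $J$-constant.
\end{enumerate}
For (B), the equation of the constant line is a section of $\ma{F}_J$, which in $\ma{F}_{J\smallsetminus i}$ is divisible by the equation of $\lambda_i$. So it maps to zero in $\ma{Q}_j$, for $j\in J'\smallsetminus J$. Then over a general line of $S$ there is a constant section meeting the centers of $D_j$ and $E_i$. Its transform has degree $\leq 0$, which is impossible.
\end{parg}

\begin{parg}\label{P3}
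We show that every $n_j$ equals $1$. Suppose that $n_j\geq 2$, and let $J\not\ni j$ be admissible. Then $j$ is not $J$-constant, for otherwise infinitely many constant sections over lines would meet $\Gamma_j$ twice. On the other hand every $i\in J$ is $J$-constant. Otherwise each point of $\Gamma_j$ is joined to the center of $E_i$ by a constant section over a line, and these sections are infinitely many since $\lambda_j$ is not a line.

By (A) and (B), there are thus no admissible sets $J\subset J'$ with $j\in J'\smallsetminus J$ and with $|J'\smallsetminus J|=3$ or $J\neq\emptyset$. But such sets exist. The subsets of two indices with $3\nmid n_i$ realize all residues modulo $3$, so we can choose as follows.
\begin{enumerate}[$\bullet$]
\item If some $n_j$ is divisible by $3$, take $J'\smallsetminus J=\{j\}$ and $J\neq\emptyset$.
\item Otherwise, if $3\mid n_j+n_l$ for some $l$, take $J'\smallsetminus J=\{j,l\}$ and $J\neq\emptyset$.
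\item Otherwise all the $n_i$ are congruent, and we take $|J'\smallsetminus J|=3$.
\end{enumerate}

So the $\lambda_i$ are lines, and admissibility depends only on $|I|$ modulo $3$. Choose $I$ admissible with $a:=|I|\in\{3,4,5\}$. Apply \eqref{res} with $J'=I$ and $|I\smallsetminus J|=3$. By (A) the cokernel is $\bigoplus\ol_{\lambda_i}$, so the first map is diagonal in suitable bases. Hence every $i\in I$ is $I$-constant, and the constant lines are distinct. By (B) we get $b:=k-a\leq 2$.

For $i\in I$ and $j\notin I$, exchanging $i$ and $j$ gives a bundle isomorphic to $\ma{F}_I$, so $\chi(\ma{Q}_i)=\chi(\ma{Q}_j)$. When $\ma{F}_I=\ol^{\oplus 3}$ we have $\ma{Q}_i=\ol_{\lambda_i}(1)$. So $\Gamma_j$ has bidegree $(1,1)$. It meets the center of $E_i$ over $\lambda_i\cap\lambda_j$, and $X$ is as in $(iii)$.
\end{parg}

\begin{parg}\label{link}
Let $D_0$ be of flip type, and $V_0$ a ruling class with $D_0\cdot V_0=1$. Set $u:=V_0+C_{D_0}$, and let $\sigma'\ni D_0$ be a fixed face orthogonal to $u$. For each member $D_i$ of flip type, set $V_i:=u-C_{D_i}$. We call $D_i$ \emph{active} if $V_i$ is a ruling class, and we let $E_i$ be the sum of the divisors it rules.

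\emph{Every member $B$ of type $(3,2)$ is a satellite of every active $D_i$.} Indeed $C_B\neq V_i$, so $0\leq B\cdot V_i=-B\cdot C_{D_i}$, and both numbers vanish. If $B$ were disjoint from $D_i$, it would also be disjoint from $E_i$, against (F3).

Let $D_i$ be active and $j\neq i$, so that $D_j\cdot V_i=0$. By \eqref{meet} and Lemma \ref{adj}$(c)$, either $D_j\cap E_i=\emptyset$, or $V_i=C_{D_j}-L$ is a simple class of $D_j$. The first case holds for at most one $j$. In the second case $D_i\cdot L=-1$, so $V_j=C_{D_i}-L$ is a simple class of $D_i$. Then $D_j$ is active, and we say that $D_i$ and $D_j$ are \emph{linked}.

\smallskip

\noindent\emph{Suppose that $|\sigma'|\geq\rho-2$, and that at least three members are of flip type. Then either \emph{(P)} holds, or all members are of type $(3,0)^Q$ and pairwise linked.}

\smallskip

Assume first that some active member is of type $(3,0)^Q$. It has no satellites, so all members are of flip type, and there are at least five. It is linked to at least three others, whose divisors $E_j$ are not proportional by \eqref{Q}. So every member is active, and is linked to all the others but at most one.

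If $D_j$ is linked to $D_i$ and $D_l$, then by \eqref{Q} and \eqref{C}, $D_j$ is of type $(3,0)^Q$ exactly when $E_i\cdot V_l>0$. So two members linked to the same pair have the same type. With five or more members, this forces all of them to be of type $(3,0)^Q$.

Suppose that $D_i$ and $D_l$ are not linked. Choose $D_j$ and $D_{j'}$ linked to each other and to both. Computing on $D_{j'}$ gives $E_i\cdot V_j>0$. But $V_j$ is the class of a curve in $D_l$, which is disjoint from $E_i$. So all pairs are linked.

Assume now that all active members are of type $(3,1)^{\sm}$. The divisor $D_0$ is linked to some $D_1$. A third member of flip type cannot be disjoint from both fixed divisors $E_0$ and $E_1$. So some $D_j$ is linked to two members $D_i$ and $D_l$.

By \eqref{C} we have $E_i\cdot V_l=0$. Also $E_i\cdot C_{D_l}=0$, whether or not $D_i$ and $D_l$ are linked. Thus $E_i\cdot u=0$ and $E_i\cdot C_{D_i}=1$, so $D_i+E_i$ is movable. The same holds for $D_l+E_l$. The class $u$ is free, by the last step in the proof of Lemma \ref{low}. It is orthogonal to $\sigma'$ and to $D_i+E_i$, so it defines a movable facet.

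For this facet $e\neq 2$ by Lemma \ref{low}$(a)$, because it contains two satellites of $D_j$. So $e=3$ and $h=u$. If $T=\pr^1$, then $D_i+E_i$ and $D_l+E_l$ are distinct fibers, and $E_i$ is disjoint from $D_l$ and $E_l$, against (F3). Hence $\dim T=2$, and (P) holds.
\end{parg}

\begin{parg}\label{cubic}
In the second alternative of \ref{link}, let $m_{ij}$ be the number of planes of class $L_{ij}:=C_{D_j}-V_i$. By \eqref{Q}, $m_{ij}=E_i\cdot V_l$ for every $l\neq i,j$. So all the $m_{ij}$ are equal to some $m\geq 1$, and
\begin{equation}\label{m}
E_i\cdot u=2m,\qquad E_i\cdot C_{D_j}=m\ \ (j\neq i),\qquad E_i\cdot C_{D_i}=m+2.
\end{equation}
We show that \emph{if $r:=|\sigma'|$ equals $\rho-1$, then $X$ is as in $(ii)$.}

Let $Z$ be the Fano variety given by Lemma \ref{face}$(c)$. It has Picard number one. Set $H:=-K_Z/3$, so that
$$E_i=2mH-2D_i-m\sum_jD_j.$$
Let $L$ be a plane of some $D_j$, whose class is none of the $L_{ij}$. Put $\mu_i:=-D_i\cdot L$ and $M:=\sum\mu_i$. For $i\neq j$ we have $E_i\cdot L=0$, that is
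\begin{equation}\label{mu}
6\mu_i=m(M-2).
\end{equation}
In particular $M\geq 2$, and this also holds for the planes $L_{ij}$. By \eqref{flip}, $0<(-K_X)^3\cdot D_i=16-\sum_L\mu_i$. So the number $N$ of flipped planes is at most $15r/2$. From
$$0<(-K_X)^4=81H^4-32r+N$$
and $r\geq 6$, we get $H^4>9/5$.

The divisor $H-D_0$ is trivial on the curves ruling $E_0$, so $(H-D_0)^3\cdot E_0=0$ on $X$. The flipped planes meeting $E_0$ are the $L_{0j}$, on which $H-D_0$ is trivial, and those that belong to $D_0$ only. By \eqref{mu} the latter have $\mu_0=2$. If there are $n$ of them, \eqref{flip} gives
$$2mH^4-2(m+2)+4n=0.$$
So $n=0$, and $(m,H^4)$ is $(1,3)$ or $(2,2)$. As $3H$ and $2mH$ are Cartier, so is $H$. Thus $Z$ is a terminal del Pezzo variety of degree $3$ or $2$. It is therefore a cubic, or a double cover of $\pr^4$ (see \cite[Th.~1.2]{KP}).

In the second case, consider the four exceptional lines joining $\w{D}_0$ to $\w{D}_1$ and $\w{D}_2$. They lie over two lines of $\pr^4$, so they meet the quadric $\w{D}_0$ in four coplanar points. The conic through these points contradicts (F1). Hence $Z$ is a cubic.
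\end{parg}

\begin{parg}\label{claim}
Assume from now on, by contradiction, that $X$ is not as in $(ii)$ and that (P) fails. In \ref{claim}--\ref{five} we prove the following.

\smallskip

\noindent\textbf{Claim.} \emph{Let $\tau$ be a facet containing a divisor $D$ of flip type. Then one of the following holds:
\begin{enumerate}[$(1)$]
\item $h$ is $D$-decomposable, and $\tau$ contains at most two satellites of $D$; moreover $e=2$ if $D$ is of type $(3,0)^Q$;
\item $\tau$ is a fixed face, and contains at least four satellites of $D$.
\end{enumerate}}

\smallskip

We choose $\sigma$ in \S\ref{facets} so that it contains $D$ and all its satellites in $\tau$. We begin with two observations.
\begin{enumerate}[(O1)]
\item If $T=\pr^1$ and one fiber contains a ruled divisor $G$, then all vertical members lie in this fiber. Indeed $G$ contains no exceptional plane, so in $X$ it is disjoint from the components of the other fibers, and (F3) applies.
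\item If $Z=\pr^4$ and two centers are curves, then neither is a line. Otherwise the projection from this line gives a facet with $e=3$ and $\dim T=2$. The lines meeting both curves rule a divisor, so (P) would hold.
\end{enumerate}

If $e=2$, then (1) holds by Lemma \ref{low}$(a)$.

Let $e=3$. If $h$ is $D$-decomposable, then $D$ is not of type $(3,0)^Q$, because by Lemma \ref{low}$(b)$ the class $2h$ would be a sum of three free classes of degree $2$. So (1) holds.

Otherwise $V:=h-C_D$ rules a divisor $G$. As (P) fails, $\dim T\leq 1$, and we apply \ref{link} to $\sigma$. Suppose that three members are of flip type. Then all are of type $(3,0)^Q$. If $T=\pr^1$, the divisor $E_i$ lies in a fiber, against \eqref{m}. If $T$ is a point, \ref{cubic} gives $(ii)$. So all members but at most two are satellites of $D$. If $T$ is a point, this is (2).

It remains to exclude $T=\pr^1$, with at least three satellites in $\sigma$. They are all vertical. Otherwise Lemma \ref{facet}$(c)$ gives a free class of degree $2$ orthogonal to $D$ and to two satellites. By (O1) they lie in one fiber.

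If $D$ is vertical, then $G$ lies in this fiber too. As $G\notin\sigma$, it is the component that is not contracted in $Z$. So $G\cdot C_E>0$ for a satellite $E$, while $E\cdot V=0$. This contradicts Lemma \ref{ruled}$(c)$.

If $D$ is horizontal, then $\Gamma$ has degree $\geq 3$ over $T$, by \eqref{C}. On a $K$-negative model, the general fiber is a Fano $3$-fold obtained by blowing up at least three points. But a Fano blow-up of a point in dimension $\geq 3$ has Picard number $\leq 3$ \cite{BCW}.
\end{parg}

\begin{parg}\label{four}
Let $e=4$, with $T$ a point. We show that (2) holds.

\emph{No member $D'$ has a carrier $E\in\sigma$.} Otherwise $u:=h-C_E$ is free by Lemma \ref{facet}$(c)$, and $E\cdot u=1$. If $u$ is $D'$-decomposable, then $u=C_E+C_a+C_b$. So $h=(C_E+C_a)+(C_E+C_b)$ is a sum of two free classes, which is impossible.

Hence \ref{link} applies to $D_0=D'$ and $\sigma\smallsetminus E$. This face contains no satellite of $D'$, so all its members are of type $(3,0)^Q$ and linked to $D'$. Now $V_0$ is a simple class of each $D_j$ with $j\neq 0$, and $E\cdot V_0=0$. By \eqref{Q}, $E$ is not a carrier of $D_j$. So $E$ is disjoint from all these $D_j$, against (F3).

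By Lemma \ref{low}$(b)$, no simple class of a member, and no curve $\Gamma$ of a linear member, is orthogonal to $\sigma$. We deduce that \emph{if $D'\neq D''$ are members of flip type, then $h-C_{D'}$ is not free.}

Indeed, this class would be $D''$-decomposable, of degree $1$ on $D'$. So it would be $C_a+C_b$, or $\Gamma+C_a$ with $D''$ linear and $D'\cdot C_a=1$. In the latter case $E_a$ is not adjacent to $D'$, so by \eqref{C} there is no satellite of $D''$ in $\sigma$. In both cases the two summands are non-negative on all members. One of them is then orthogonal to $\sigma$, a contradiction.

Suppose now that there are two members of flip type. By Lemma \ref{facet}$(c)$, no center is a curve. A member of type $(3,2)$ would be disjoint from both, so all members are of type $(3,0)^Q$. Take $Z$ as in Lemma \ref{face}$(c)$, and let $p$ be the center of $D$.

No rational curve of degree $\leq 3$ passes through $p$. Its transform would be a $1$-curve or an exceptional line. It would give either a simple class orthogonal to $\sigma$, or a $1$-curve $V$ and a member $D'$ with $V+C_{D'}\in\sigma^\perp$. By Lemma \ref{low}$(c)$, the latter gives again a simple class in $\sigma^\perp$, or a free class of degree $3$ in $\sigma^\perp$.

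So a limit of the curves $h$ through $p$ is irreducible. Its transform is a $2$-curve of class $h-C_D$, and moves in dimension $\geq 3$. The images in $Z$ pass through $p$ and do not break, so by bend-and-break they cover $Z$. Thus $h-C_D$ is free, a contradiction.

Hence $D$ is the only member of flip type. At most one of the others is disjoint from $D$, and (2) holds.
\end{parg}

\begin{parg}\label{bundle}
Let $e=4$ and $T=\pr^1$, so that $Z$ is a $\pr^3$-bundle. We show that (1) holds. By (F4), at most three members are horizontal, hence at least two are vertical. Lemma \ref{face}$(b)$, applied to lines in the fibers, gives the following. A curve center that is vertical is a line. A curve center that is horizontal is a section, and is then the only curve center.

No center is a point. Suppose that the center $p$ of $D'$ is one. The lines through $p$ in its fiber rule a divisor, so by (O1) all vertical centers lie in this fiber. The members of type $(3,2)$ are the carrier of $D'$ and at most one other, so at least three are of flip type. Hence the fiber contains a second point center or a curve center. The first contradicts Lemma \ref{ruled}$(b)$. The second gives infinitely many curves of negative degree.

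No curve center is horizontal. Otherwise the vertical members are of type $(3,2)$, and disjoint from the general fiber. By (F3) they are satellites of $D$, so by \eqref{C} the center of $D$ has degree $\geq 2$ over $T$.

No surface center is vertical. By (O1) it would lie in the same fiber as the center of $D$. The lines in this fiber that meet the center of $D$ would then contradict Lemma \ref{ruled}$(b)$.

So the centers are at most three surfaces and at least two vertical lines. We have $h=\Gamma+\sum(E\cdot\Gamma)C_E$, the sum being over the satellites of $D$ in $\sigma$. This gives (1), unless there are three of them.

In that case, consider the other facet $\tau'$ containing $\sigma$, with its fibration $Z'\to T'$. The variety $Z'$ is toric and locally factorial, hence smooth.
\begin{enumerate}[$\bullet$]
\item If $\dim T'\geq 2$, then $\tau'$ has $e\leq 3$ and violates the Claim, which we have proved in this case.
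\item If $T'=\pr^1$, then $Z'$ is a $\pr^3$-bundle. The formula for $h$ holds for $\tau'$ too, so $\tau'=\tau$.
\item If $T'$ is a point, then $Z'=\pr^4$, and $Z$ is its blow-up along a plane. The vertical lines map to lines, against (O2).
\end{enumerate}
\end{parg}

\begin{parg}\label{five}
Finally let $e=5$, so that $Z=\pr^4$ and $|\sigma|\geq 6$. We show that (2) holds.

Suppose that the center $p$ of a member $D_0$ is a point, and let $E\in\sigma$ be its carrier. Considering the lines through $p$, we see that no center is a curve. Any other member of type $(3,2)$ is disjoint from $D_0$. So there are at most two surfaces, and at least four points. If there were two surfaces, one of the corresponding divisors would be disjoint from two members. So $E$ is the carrier of all the other members $D_j$.

The lines through $p$ give the free class $h-C_{D_0}-C_E$, of degree $2$. For $j\neq 0$ it is $D_j$-decomposable, and it has degree zero on $E$. So $V_0:=h-C_{D_0}-2C_E$ is a simple class of $D_j$. By \ref{link}, applied to $\sigma\smallsetminus E$, all the $D_j$ are of type $(3,0)^Q$.

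The only simple class of $D_0$ orthogonal to $\sigma\smallsetminus E$ is $C_E$. Indeed by \eqref{Q} any other has the form $xh-C_E$ with $x\in\mathbb{Z}$, and this cannot have degree $1$. Now consider the other facet containing $\sigma\smallsetminus E$. By the previous cases it has $e=2$ or $e=5$. If $e=2$, its class is a sum of two simple classes of $D_0$, both orthogonal to $\sigma\smallsetminus E$; but $2C_E$ is not free. If $e=5$, it contains a second carrier of $D_0$, which gives a second such simple class. Both are impossible, so no center is a point.

Suppose that three members $D_0,D_1,D_2$ have curves as centers, of degrees $\delta_0,\delta_1,\delta_2$ in $\pr^4$. The join $G$ of the first two is ruled by $V=h-C_{D_0}-C_{D_1}$, and $G\cdot V$ is a positive multiple of $\delta_0\delta_1-\delta_0-\delta_1$. By Lemma \ref{ruled}$(c)$, $G\cdot C_E=0$ for every member $E$ of type $(3,2)$. So $G$ is positive on the curve $\Gamma$ of $D_2$, and meets $D_2$. By \eqref{meet} it is a satellite of $D_2$, and $G\cdot V=-1$. Then $\delta_0=1$ or $\delta_1=1$, against (O2).

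So at most two members are of flip type. If there are two, $D$ and $D'$, we apply the first statement of \ref{link} to $u=h-C_{D'}$: all the other members are satellites of $D$. If there is one, all the others but at most one are satellites. This gives (2), and proves the Claim.
\end{parg}

\begin{parg}
We now exclude a divisor $D$ of type $(3,1)^{\sm}$. The classes $h$ of the facets containing $D$ span $D^\perp$, which has dimension $\geq 6$. If $D$ had at most two satellites, by the Claim these classes would lie in a space of dimension $\leq 3$. So $D$ has three satellites $E_1,E_2,E_3$.

Let $\sigma_0$ be maximal among the fixed faces that contain $D,E_1,E_2,E_3$ and no other satellite of $D$. By the Claim, every facet containing $\sigma_0$ satisfies (2). So $\sigma_0$ is not a facet, and every proper face containing it is fixed. Hence $\Eff(X)$ is generated, modulo the span of $\sigma_0$, by further satellites of $D$. If $E$ is one of them, then $C_E$ is zero on $\sigma_0$ and non-positive on all these generators. So it is non-positive on an ample divisor, which is absurd.
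\end{parg}

\begin{parg}\label{endQ}
Thus all divisors of flip type are of type $(3,0)^Q$. Let $D$ be one, with simple classes $C_1,\dotsc,C_t$. By the Claim they span $D^\perp=\N(Y)$. In particular $t\geq 6$, and the matrix $(m_a-2\delta_{ab})$ is invertible, so they form a basis.

The cone $\Eff(Y)$ is dual to the cone generated by the free classes $C_a+C_b$ of Lemma \ref{low}$(b)$. So the vectors of the dual basis span extremal rays. By (F4) they correspond to divisors $D_1,\dotsc,D_t$ adjacent to $D$, with $D_a\cdot C_b=0$ for $b\neq a$, and $x_a:=D_a\cdot C_a>0$. By Lemma \ref{adj}, these are exactly the divisors of flip type adjacent to $D$, and the other adjacent divisors are carriers of $D$.

Fix $j$. By \eqref{meet} and (F3), $C_a$ is a simple class of $D_j$ for all $a\neq j$ but at most one. Since $E_a\cdot C_b>0$ for $b\neq a$, every $E_a$ meets $D_j$, so there is no exception. By \eqref{Q}, applied to $D_j$, we get $E_a\cdot C_{D_j}=m_a$ for $a\neq j$. On $D^\perp$ we have $E_a=-m_aK_X-\frac{2}{x_a}D_a$. Evaluating on $C_{D_j}$ gives
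$$D_a\cdot C_{D_j}=\frac{m_ax_a}{2}>0.$$
As $D$ was arbitrary, no three divisors of flip type are pairwise adjacent.

Let $\phi$ be the face of $\Eff(X)$ orthogonal to $C_1+C_2$, $C_1+C_3$ and $C_2+C_3$. It contains $D$, and the divisors in $\phi$ adjacent to $D$ are $D_4,\dotsc,D_t$. Each of them again has $C_1,C_2,C_3$ as simple classes. So by connectedness all the generators of $\phi$ are of type $(3,0)^Q$. Hence a fixed face in $\phi$ has at most two members, while $\dim\phi\geq 4$.

After contracting a maximal fixed face in $\phi$, we get a fibration whose base has Picard number $\geq 2$. Its general fiber contains independent curve classes, so the base is a surface. Let $f\colon X'\to S$ be given by (F5). The contracted divisors map to points, so $\phi$ is generated by the divisors that do not dominate $S$.

No divisor of type $(3,0)^Q$ is a component of the reducible preimage of a curve. So $\phi=f^*\Eff(S)$, and $\rho_S\geq 4$. But such a surface dominates some $\mathbb{F}_n$ with $n\geq 1$, so it has three curves that can be contracted together. They give a fixed face with three members in $\phi$, a contradiction.

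This shows that $X$ is as in $(i)$, $(ii)$ or $(iii)$.
\end{parg}

\begin{parg}\label{exiii}
We turn to existence. For $(i)$ see \cite{C15,CCF}. For $(iii)$, let $\Sigma\subset\pr^4$ be a smooth cubic scroll, and $q_1,\dotsc,q_7$ general points on it. Let $H$ be the hyperplane class, and $D_i$ the exceptional divisor over $q_i$.

The Fano model $\ma{G}$ of the blow-up at these points is obtained by flipping the $21$ lines $\overline{q_iq_j}$ and the rational normal quartic $R$ through the $q_i$. Its cone of curves is generated by $64$ disjoint-from-generic exceptional loci, each a single exceptional plane \cite{C15,AC}. They are the $22$ planes just created, the $35$ planes through three of the points, and the cones $J_i$ over $R$ with vertex $q_i$.

The class $H_i:=2H-D_i-\sum_jD_j$ has degree $0$ or $1$ on the lines of each of these planes. So $H_i':=-K_{\ma{G}}-H_i$ is nef. One checks on the list that $\sum H_i'$ is ample, and that $\sum_{j\neq i}H_j'$ vanishes only on $J_i$.

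The projection of $\Sigma$ from $q_i$ is a smooth quadric surface. The cone over it gives a divisor in $|H_i|$ containing the transform $\w{\Sigma}$ of $\Sigma$. It does not contain $R$, since no twisted cubic on a quadric passes through six general points. As $H_i$ is trivial on $R$ and on $J_i$, this divisor is disjoint from them, and so is $\w{\Sigma}$. The surface $\w{\Sigma}$ also avoids the $21$ lines, because $\Sigma$ is cut out by quadrics.

Let $X\to\ma{G}$ be the blow-up of the smooth surface $\w{\Sigma}$, with exceptional divisor $E$. Let $E_i\in|H_i-E|$ be the transform of the quadric cone. Then
$$-K_X=H_i'+E_i\qquad\text{for every }i,$$
and $-K_X$ is big. The net of quadrics through $\Sigma$ makes the blow-up of $\pr^4$ along $\Sigma$ a $\pr^2$-bundle over $\pr^2$. The $E_i$ lie over seven general lines, so no three of them meet. The intersection $E_i\cap E_j$ is a fiber blown up at two points, with the line through them contracted. So it is $\pr^1\times\pr^1$, and $-K_X$ restricts to $\ol(1,1)$.

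Suppose that $-K_X\cdot C\leq 0$. Then $C$ is not contracted in $\ma{G}$, and there is an $i$ such that $C\not\subset E_j$ for all $j\neq i$. For these $j$ we get $H_j'\cdot C=E_j\cdot C=0$. So $C$ maps into $J_i$, which is disjoint from $\w{\Sigma}$. Then $-K_X\cdot C>0$, a contradiction.

Hence $X$ is Fano with $\rho_X=9$. The $\pr^2$-bundle shows that (P) holds, so $X$ is as in $(iii)$, with $(a,b)=(5,2)$.

In the notation of \ref{P3}, contracting $D_j$ with $j\notin I$ lowers $b$, and contracting $E_i$ with $i\in I$ lowers $a$. By (F2) the result is Fano. It is smooth in the second case too: the fibers of $E_i\to\lambda_i$ are $\mathbb{F}_1$ or $\pr^1\times\pr^1$, and none is contracted to a point. This gives the other five pairs $(a,b)$.
\end{parg}

\begin{parg}\label{exii}
For $(ii)$, let $\ma{N}^+$ be the moduli space of semistable rank $2$ quasiparabolic bundles on $\pr^1$, with eight marked points and weights $\{0,\frac12\}$. It is a normal Fano $5$-fold with isolated singularities. It is isomorphic in codimension one to the blow-up of $\pr^5$ at eight points \cite{Ba,AM}. In particular its class group has rank $9$.

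Let $C$ be the genus $3$ curve branched at the marked points. There is a morphism, of degree two onto its image, from $\ma{N}^+$ to the moduli space of rank $2$ bundles on $C$ with trivial determinant (see \cite{Ku,C15}). Let $\Theta$ be the pull-back of the theta line bundle. It is globally generated by \cite{Be}.

Varying a single flag, in a general bundle or in an elementary transform of it, gives a curve of anticanonical degree $2$. It maps to a family of Hecke modifications at one point of $C$, so it has degree $1$ on $\Theta$. On the blow-up of $\pr^5$ these curves are the lines through one point and the rational normal curves through seven points, and their classes span. Hence $-K_{\ma{N}^+}=2\Theta$. Thus $|\Theta|$ is the system of cubics singular at the eight points.

A general $X\in|\Theta|$ is a smooth Fano $4$-fold. It has $\rho_X=9$, by the Lefschetz theorem for class groups \cite{RS}. Its transform in the blow-up of $\pr^5$ is normal, and its class group is generated by restrictions of Cartier divisors. So this transform is a SQM of $X$, and it is smooth by (F1). Therefore $X$ is as in $(ii)$, with $r=8$.

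To lower $r$, contract one divisor of type $(3,0)^Q$. By (F2) the result is Fano. Then deform the cubic, keeping only the other double points. This is possible because the double points impose independent conditions, see \ref{irr}. The flips deform with the cubic, and ampleness is an open condition.
\end{parg}

\begin{parg}\label{irr}
Having a Fano model is an open condition in a smooth family, since exceptional lines deform and can be flipped in families. So it remains to see that in each case the data lie in an irreducible family. This is clear for $(i)$.

In $(ii)$, flips preserve $\chi(-K)$, so $h^0(X,-K_X)=55-6r$. This means that the double points impose independent conditions on cubics. The data thus lie in a projective bundle over an open subset of $(\pr^5)^r$.

In $(iii)$ we choose the curves first. For each surface we then choose a point on each curve, and two lines through the projections of these points. For $b\leq 1$ this is clearly irreducible. For $b=2$, the choices for one surface are defined by four equations in a smooth $6$-fold. They have dimension $2$ for every disjoint pair of curves, and are irreducible for a general pair. So they form a flat family, whose fibered powers are irreducible. This concludes the proof of the Theorem.\qed
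\end{parg}

\section{Final remarks}
\subsection{The invariants}
The values of $h^0(-K)$ in the table are computed on the blow-ups. By \eqref{flip}, each flip raises $(-K)^4$ by one, so for the degree we only need to count the exceptional lines on a general member.

In $(ii)$, by \eqref{mu}, these are the lines joining two double points and, for $r=8$, the rational normal quintic through all of them. In $(iii)$ there are the $ab$ fibers over the points where a curve meets a surface. For $b=2$ there are also two lines joining the curves, one in a fiber of each projection. The blow-up of $\ma{G}$ in \ref{exiii} has degree $37$. This shows that there are no others for $(5,2)$, and hence none in the remaining cases. The invariants distinguish the twelve families.

\subsection{Rationality}
All the $4$-folds in the Theorem are rational. So a Fano $4$-fold with $b_2\geq 7$ is rational, except possibly when it is the blow-up of a smooth cubic along planes. We have not addressed the number of deformation families of these last blow-ups, see \cite{Se}.

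\subsection{Comparison with earlier statements}\label{clause}
By \ref{web}, case $(ii)$ of \cite[Th.~1.3]{C25} does not occur.

Projecting a cubic from one of its double points presents the $4$-folds in $(ii)$ as blow-ups along the transform of a singular sextic K3 surface in $\pr^4$. These are the $4$-folds of \cite[Th.~1.11$(ii)$]{CS}, where it is asserted in addition that $\rho_X=7$. By \ref{exii} this clause has to be dropped, and the family with $r=8$ has to be taken into account in \cite[Th.~1.4]{C25}.

We do not invoke that clause. We do take (F3), (F4) and \cite[Th.~1.2]{C25} as stated, and their proofs rely in part on \cite{CS}. The only $4$-folds which the clause excludes are those in $(ii)$ with $r=7,8$, and these belong to our list.

\end{document}
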